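\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cJ}{\mathcal J}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\fr}{\mathrm{free}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Berry--Esseen for all eigenvalues]
{A Berry--Esseen theorem for all eigenvalues of a sum of independent random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compare a sum of independent selfadjoint $d\times d$ random matrices with the operator-valued semicircular element of the same mean and covariance. With high probability, every eigenvalue lies within $C(v\sqrt{\log d}+L\log d\sqrt{\log\log d})$ of the corresponding quantile. Here $v^2$ is the norm of the covariance matrix of the entries and $L$ bounds the Hilbert--Schmidt norms of the summands. This is optimal up to a power of $\log\log d$, and it has the Berry--Esseen order $n^{-1/2}$ in the number of summands. No regularity of the limit is assumed. The estimate extends to selfadjoint polynomials in several sums.
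\end{abstract}

\maketitle

\section{Introduction}

Operator-valued semicircular elements describe two kinds of sums. They are the limits of sums which are free with amalgamation, and they approximate sums of classically independent random matrices. In both cases one would like an analogue of the Berry--Esseen theorem, which compares distribution functions with an error of order $n^{-1/2}$.

For scalar free variables this order is known \cite{CG,MaS}. In the operator-valued case Speicher \cite{Spe} proved it for Cauchy transforms, by methods of Haagerup and Thorbj{\o}rnsen \cite{HT}, and raised the problem of estimating the distributions of polynomials; see also \cite{MS}. His bound contains high powers of the inverse imaginary part of the argument. Such powers lower the rate on passing to distribution functions; Banna and Mai \cite{BM} obtain $n^{-1/14}$ in the L\'evy distance.

A similar loss occurs for independent random matrices, which are our subject. Let
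\begin{equation}\label{eq:model}
X=A+X_1+\dots+X_n,
\end{equation}
where $A\in M_d(\CC)$ is selfadjoint and deterministic, and the $X_i$ are independent, centered and selfadjoint. Choose selfadjoint matrices $A_a$ such that $\EE[(X-A)T(X-A)]=\sum_aA_aTA_a$ for all $T$. The free model of $X$ is
$$X_\fr=A\otimes1+\sum_aA_a\otimes s_a ,$$
where the $s_a$ are free standard semicircular elements in a tracial $W^*$-probability space $(\cA,\tau)$. We write $\Tr$ for the unnormalized trace and $\|\cdot\|_2$ for the Hilbert--Schmidt norm, and we put
$$\sigma^2:=\|\EE(X-A)^2\|,\qquad v^2:=\sup_{\|T\|_2\le1}\EE|\Tr T(X-A)|^2 .$$
Suppose that $\|X_i\|\le R$. By the work of Bandeira, Boedihardjo and van Handel \cite{BBvH}, of Bandeira, Cipolloni, Schr\"oder and van Handel \cite{BCSvH}, and of Brailovskaya and van Handel \cite{BvH}, the Hausdorff distance between the spectra of $X$ and $X_\fr$ is with high probability at most a constant times
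\begin{equation}\label{eq:known}
v^{1/2}\sigma^{1/2}(\log d)^{3/4}+R^{1/3}\sigma^{2/3}(\log d)^{2/3}+R\log d .
\end{equation}
For normalized sums the middle term is of order $n^{-1/6}$. Further comparison theorems for the extreme eigenvalues are due to Tropp \cite{Tro2}. Much finer results hold for mean-field models \cite{EYY,AEK}, but they depend on regularity and stability properties of the limit.

We will prove a bound which is linear in the small parameters, does not involve $\sigma$, and locates each eigenvalue. For a selfadjoint $Y$ in $M_d(\CC)$ or $M_d(\cA)$ let
$$\nu_Y(x):=(\Tr\otimes\tau)\bigl[1_{(x,\infty)}(Y)\bigr]$$
be its counting function, and define
$$D(Y,Z):=\inf\{\delta>0\mid \nu_Y(x+\delta)\le\nu_Z(x),\ \nu_Z(x+\delta)\le\nu_Y(x)\text{ for all }x\}.$$
This is the $\infty$-Wasserstein distance of the spectral distributions. It dominates their L\'evy distance and the Hausdorff distance of the spectra. If $\lambda_1(X)\ge\dots\ge\lambda_d(X)$ are the eigenvalues of $X$, then $\lambda_k(X)$ lies within $D(X,X_\fr)$ of every quantile of $X_\fr$ whose order, counted from the top, is strictly between $(k-1)/d$ and $k/d$. Our main theorem is the following.

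\begin{theorem}\label{thm:main}
Let $X$ be as in \eqref{eq:model} and assume that $\|X_i\|_2\le L$ for all $i$. Put
$$\delta_t:=v\sqrt t+L\,t\sqrt{\log t}.$$
There is an absolute constant $C$ such that, for all $t\ge3+\log d$,
$$\PP\bigl[D(X,X_\fr)>C\delta_t\bigr]\le e^{-t}.$$
\end{theorem}

For $X=A+(Y_1+\dots+Y_n)/\sqrt n$ with identically distributed $Y_i$, the parameter $v$ does not depend on $n$, and $L$ is of order $n^{-1/2}$. For a matrix with independent entries bounded by $1$, and with arbitrary means and variances, all eigenvalues are determined up to $O(\log d\sqrt{\log\log d})$. This applies, for instance, to random subgraphs and random signings of any graph, where the error in \eqref{eq:known} grows like the cube root of the degree.

Neither term of $\delta_t$ can be improved substantially. Let $X$ be diagonal with independent entries of variance $v^2$, so that $\|X_\fr\|=2v$. If the entries are normalized sums of many random signs, then $\lambda_1(X)\sim v\sqrt{2\log d}$. If they are sums of many centered Bernoulli variables with total variance close to $1$, then $v$ and $L$ are close to $1$, and $\lambda_1(X)\sim\log d/\log\log d$. So at most a factor $(\log\log d)^{3/2}$ is lost. The order $n^{-1/2}$ is also attained when $v$ is negligible. Take $X_i=(u_iu_i^*-1)/\sqrt{nd}$, with $u_i$ uniform on the sphere of radius $\sqrt d$, and let $d,n\to\infty$ proportionally. Then $L\le\sqrt{d/n}$ and $\|X_\fr\|\to2$, whereas the Marchenko--Pastur edge is at $2+\sqrt{d/n}$.

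Theorem \ref{thm:main} concerns independent summands, not free ones, and it uses their Hilbert--Schmidt norm where \eqref{eq:known} uses the operator norm. The two norms are comparable for summands of bounded rank. For summands of large rank, such as random unitaries, \eqref{eq:known} can be better. We have not been able to replace $L$ by $R$.

In the proof we reveal the summands gradually and replace the unrevealed part by a semicircular element. The resulting counting function is followed at an arbitrarily small distance from the real axis. There its second derivative contains the inverse of the stability operator of the Dyson equation, for which we have no useful bound. We add a small auxiliary noise which cancels this term exactly. The price of the noise is controlled by a potential, whose minimizer supplies precisely the weight in which the noise is small. The same cancellation absorbs the fluctuations of the conditional covariance, and this is what gives the linear dependence on $L$.

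Several ingredients come from earlier work. Interpolation between classical and free variables is used in \cite{CGP,BBvH,WLZ}, and martingale embeddings are used for central limit theorems in \cite{EMZ}. Our way of moving the argument of the Cauchy transform is related to the random characteristics of \cite{vSW}. The potential is suggested by Lehner's formula \cite{Leh} and by the barrier method \cite{BSS}. The crossing estimate \eqref{eq:cross} is a weighted form of one in \cite{BBvH}, and the use of ultracontractivity in Section \ref{ss:end} follows \cite{BC,BCSvH}.

Section \ref{sect:multi} derives the multivariate version from Theorem \ref{thm:main}. Section \ref{sect:proof} contains the proof of Theorem \ref{thm:main}.

\section{Multivariate version}\label{sect:multi}

\subsection{Setting}
Consider sums $X^{(j)}=A^{(j)}+\sum_iX_i^{(j)}$, $j=1,\dots,r$, of the form \eqref{eq:model}. The tuples $(X_i^{(1)},\dots,X_i^{(r)})$ are independent for different $i$, with arbitrary dependence inside a tuple. Let $v$ and $L$ bound the parameters of all $r$ sums. The free models $X^{(j)}_\fr$ are defined jointly: the real and imaginary parts of all their entries form a semicircular family with the same means and covariances as in the classical model.

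\begin{theorem}\label{thm:poly}
Let $p$ be a selfadjoint non-commutative polynomial, and assume $\|X^{(j)}_\fr\|\le K$ for all $j$. If $t\ge3+\log d$ and $\delta_t\le1$, then with probability at least $1-e^{-t}$
$$D\bigl(p(X^{(1)},\dots,X^{(r)}),\,p(X^{(1)}_\fr,\dots,X^{(r)}_\fr)\bigr)\le C(p,K)\,\delta_t .$$
\end{theorem}

\subsection{Reduction to a single sum}
In this subsection constants depend on $p$ and $K$. By the selfadjoint linearization trick \cite{And,BMS} there is a selfadjoint linear pencil
$$P(Y)=c_0\otimes1+\sum_jc_j\otimes Y_j=\begin{pmatrix}0&u^*\\u&Q\end{pmatrix}$$
with a $1\times1$ upper left corner, such that $Q$ has a polynomial inverse and $p=-u^*Q^{-1}u$.

Let $Y$ range over a bounded set of selfadjoint tuples in $M_d(\CC)$ or $M_d(\cA)$. For $|w|\le w_0$, with $w_0>0$ small, $Q(Y)-w$ has a uniformly bounded inverse. Deforming $Y$ to $0$, we see that the trace $\kappa$ of its positive spectral projection depends neither on $Y$ nor on $w$. The Schur complement of $Q(Y)-w$ in $P(Y)-xe_{11}-w$ is $p(Y)-x+O(|w|)$. Congruence preserves the trace of the positive spectral projection, so
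\begin{equation}\label{eq:schur}
\nu_{p(Y)}(x+C|w|)\le\nu_{P(Y)-xe_{11}}(w)-\kappa\le\nu_{p(Y)}(x-C|w|).
\end{equation}

For fixed $x$, the matrix $P(X)-xe_{11}$ has the form \eqref{eq:model}, with parameters at most $v\sum_{j\ge1}\|c_j\|_2$ and $L\sum_{j\ge1}\|c_j\|_2$. Its free model is $P(X_\fr)-xe_{11}$. We apply Theorem \ref{thm:main}, with a large multiple of $t$, to the $X^{(j)}$ and to these matrices at the $d$ points
$$x=x_k+\delta_t,\qquad x_k:=\inf\{x\mid\nu_{p(X_\fr)}(x)<k\}.$$
With probability at least $1-e^{-t}/2$, the $X^{(j)}$ are then bounded by a constant, and \eqref{eq:schur} gives $\lambda_k(p(X))\le x_k+C\delta_t$ for all $k$. (If the required $w$ exceeds $w_0$, this follows from boundedness alone.) This says that $\nu_{p(X)}(x+C\delta_t)\le\nu_{p(X_\fr)}(x)$ for all $x$. The same argument for $-p$ completes the proof of Theorem \ref{thm:poly}.

\section{Rate of convergence for a single sum}\label{sect:proof}

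\subsection{Setting}
By a covariance we mean a map $\eta(T)=\sum_aA_aTA_a$ with finitely many selfadjoint $A_a\in M_d(\CC)$. It satisfies $\Tr[T\eta(T')]=\Tr[\eta(T)T']$. Equivalently, it is given by the positive operator $\Gamma:T\mapsto\sum_a\Tr(A_aT)A_a$ on the $d^2$-dimensional real Hilbert space of selfadjoint matrices. For complex $T$ and $z_a$ we have
\begin{equation}\label{eq:v}
\sum_a|\Tr A_aT|^2\le\|\Gamma\|\,\|T\|_2^2,\qquad\Bigl\|\sum_az_aA_a\Bigr\|_2^2\le\|\Gamma\|\sum_a|z_a|^2 .
\end{equation}
For the covariance of $X$ we have $\|\Gamma\|=v^2$, and \eqref{eq:v} gives $\sigma^2\le dv^2$. We may assume $v>0$.

Put $S_\eta:=\sum_aA_a\otimes s_a$. Its distribution over $M_d(\CC)$ depends only on $\eta$, and $\|S_\eta\|\le2\|\eta(1)\|^{1/2}$. Taking for the $A_a$ the images of an orthonormal basis under $\Gamma^{1/2}$, we can make $S_\eta$ norm continuous in $\eta$. We will also use that $S_{\eta+y^2\id}$ can be realized as $S_\eta+y\,(1\otimes s_0)$, with a further free semicircular element $s_0$.

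Most of the work goes into the following one-sided statement.

\begin{proposition}\label{prop:one}
There is an absolute constant $C$ with the following property. Let $t\ge3+\log d$, $1\le k\le d$, and $\nu_{X_\fr}(x)\le k-e^{-t}$. Then
$$\PP[\lambda_k(X)>x+C\delta_t]\le4e^{-t}.$$
\end{proposition}

Replacing $A$ by $A-x$, we may take $x=0$. We may also assume that each $X_i$ takes finitely many values, with rational probabilities. Indeed, centered laws of this kind approximate the given ones weakly, with $L$ increased by $o(1)$. Their covariances converge, so their free models converge in norm.

\subsection{The Cauchy transform}
Fix $\eps>0$. For a selfadjoint matrix $b$ and a covariance $\eta$ put
\begin{align*}
G&:=(\id\otimes\tau)\bigl[(i\eps-b-S_\eta)^{-1}\bigr],\qquad\rho:=-\tfrac1\pi\Im G>0,\\
N(b,\eta)&:=(\Tr\otimes\tau)\Bigl[\frac12+\frac1\pi\arctan\frac{b+S_\eta}\eps\Bigr].
\end{align*}
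Thus $N$ is a smooth version of $\nu_{b+S_\eta}(0)$. The Cauchy transform satisfies the Dyson equation (see \cite{HT,Spe})
\begin{equation}\label{eq:dyson}
G^{-1}=i\eps-b-\eta(G).
\end{equation}

We first collect three estimates which do not depend on $\eps$. The imaginary part of \eqref{eq:dyson} gives $\pi\rho=G(\eps+\pi\eta(\rho))G^*=G^*(\eps+\pi\eta(\rho))G$. With the notation $\av T:=\Tr(\rho T)/\Tr\rho$, it follows that
\begin{equation}\label{eq:ward}
\begin{gathered}
G\eta(\rho)G^*\le\rho,\qquad G^*\eta(\rho)G\le\rho,\\
\av{\eta(G^*G)}\le1,\qquad\av{\eta(GG^*)}\le1 .
\end{gathered}
\end{equation}

Next, if $\eta=\eta_0+y^2\id$ with a covariance $\eta_0$ and $y>0$, then
\begin{equation}\label{eq:norm}
\|G\|\le1/y .
\end{equation}
To see this, note that $H:=yG+(yG)^{-1}=(i\eps-b-\eta_0(G))/y$ has positive imaginary part. Hence every eigenvalue $z$ of $yG$ satisfies $\Im z<0$ and $\Im(z+1/z)>0$, so it lies in the lower half of the unit disc. Therefore $yG=g(H)$, where $g$ is the Cauchy transform of the standard semicircle law. Since $|g|\le1$ on the upper half plane, von Neumann's inequality gives \eqref{eq:norm}.

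Finally, let $\eta_0(T)=\sum_aA_aTA_a$ have $\|\Gamma\|\le y^2$. Then, for every matrix $G$,
\begin{equation}\label{eq:cross}
\sum_a\eta_0(GA_aG)\,\eta_0(GA_aG)^*\le y^4\|G\|^2\,\eta_0(GG^*).
\end{equation}
Indeed, fix a vector $u$, and let $e,f$ run through an orthonormal basis. The $e$-coordinate of $\eta_0(GA_aG)^*u$ is $\Tr(A_aK_eG^*)$, where $K_e:=\sum_cG^*A_cu\,e^*A_c$. The two inequalities in \eqref{eq:v} give
\begin{align*}
\sum_a\|\eta_0(GA_aG)^*u\|^2&\le y^2\|G\|^2\sum_e\|K_e\|_2^2\\
&=y^2\|G\|^2\sum_f\Bigl\|\sum_c(f^*G^*A_cu)A_c\Bigr\|_2^2\\
&\le y^4\|G\|^2\,u^*\eta_0(GG^*)u .
\end{align*}

We also need the derivatives of $N$. Differentiating \eqref{eq:dyson} with respect to $b$ shows that the stability operator
$$T\mapsto G^{-1}TG^{-1}-\eta(T)$$
is surjective, hence invertible. Let $\cJ$ be its inverse; it is symmetric for the bilinear form $\Tr(TT')$. By continuity and the implicit function theorem, $G$ is smooth in $(b,\eta)$ up to the boundary of the convex cone of covariances. Its derivative in the direction $(B,\zeta)$ is $\cJ(B+\zeta(G))$. Put
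$$\Phi:=\Tr\log G^{-1}+\tfrac12\Tr[G\eta(G)],$$
with the principal branch of the logarithm. Using \eqref{eq:dyson}, we find for the first two derivatives in the direction $(B,\zeta)$
\begin{equation}\label{eq:der}
\begin{aligned}
\Phi'&=-\Tr[GB]-\tfrac12\Tr[G\zeta(G)],\\
\Phi''&=-\Tr\bigl[(B+\zeta(G))\,\cJ(B+\zeta(G))\bigr].
\end{aligned}
\end{equation}
The function $(\Tr\otimes\tau)\log(i\eps-b-S_\eta)$ has the same derivative in $b$ as $\Phi$, and their difference tends to $0$ for $b=-c\,1$, $c\to\infty$. So the two functions agree, and
\begin{equation}\label{eq:N}
N=\tfrac1\pi\Im\Phi,\qquad N'=\Tr\bigl[\rho\,(B+\zeta(\Re G))\bigr].
\end{equation}

\subsection{Revealing the summands}\label{ss:urn}
Let $m$ be a large even multiple of the denominators of all the probabilities, and put $h:=2/m^2$. For each $i$ take an urn with $m$ balls, labelled by matrices, whose empirical distribution is the law of $X_i$. In one step we draw two balls from each urn, independently and with replacement, and give the second ball the label of the first. This is the Moran model. Different urns evolve independently.

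The empirical distribution of an urn is a martingale, and eventually all its balls carry the same label. The final label of urn $i$ therefore has the law of $X_i$, and we realize $X_i$ as this label. Let $b_j$ be the conditional mean of $X$ after $j$ steps. Let $\eta_j$ be its conditional covariance, with associated operator $\Gamma_j$.

Consider one step from a given state $(b_j,\eta_j)$. Let $Z_i$ and $Z_i'$ be the labels drawn from urn $i$, minus the current mean of that urn. They are independent and centered, their norms are at most $2L$, and $\sum_i\EE Z_iTZ_i=\eta_j(T)$. Put
$$\beta_i:=\frac{Z_i-Z_i'}m,\qquad\beta:=\sum_i\beta_i,\qquad\zeta(T):=\sum_i\frac{Z_iTZ_i-Z_i'TZ_i'}m .$$
Then
\begin{equation}\label{eq:step}
b_{j+1}=b_j+\beta,\qquad\eta_{j+1}(T)=\eta_j(T)+\zeta(T)-\sum_i\beta_iT\beta_i .
\end{equation}
Both $\beta$ and $\zeta$ are centered, and $\EE\beta T\beta=\sum_i\EE\beta_iT\beta_i=h\eta_j(T)$. In particular, $(1-h)^{-j}\Gamma_j$ is a martingale. For every matrix $G$ we also have
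\begin{equation}\label{eq:zeta}
\begin{aligned}
\EE\,\zeta(G)\zeta(G)^*&\le h\sum_i\EE Z_iGZ_i^2G^*Z_i\le4hL^2\eta_j(GG^*),\\
\EE\,\zeta(G\beta G)&=h\sum_i\EE Z_iGZ_iGZ_i .
\end{aligned}
\end{equation}

We will run the urns for $J:=3\lceil t\rceil/h$ steps. Put
$$y_j:=8v\,e^{-jh/4}+8L\sqrt{t/(1+jh)} .$$
We claim that
\begin{equation}\label{eq:chernoff}
\PP\bigl[\|\Gamma_j\|\le y_j^2\text{ for all }j\le J\bigr]\ge1-e^{-t}.
\end{equation}
Fix an integer $1\le q\le3\lceil t\rceil$. The operator $\Gamma_{q/h}$ is a sum of independent positive operators of norm at most $L^2$, one for each urn; this is where the Hilbert--Schmidt bound enters. Its mean has norm at most $e^{-q}v^2$. The matrix Chernoff bound \cite{Tro1} gives, for $a>0$,
$$\EE\Tr\exp(a\Gamma_{q/h}/L^2)\le d^2\exp(e^{a-q}v^2/L^2).$$
For $q-1\le jh\le q$, the conditional expectation of $\Gamma_{q/h}$ after $j$ steps is $(1-h)^{q/h-j}\Gamma_j\ge\Gamma_j/4$. We take $a=q/2$ and use the convexity of $\Tr\exp$ together with Doob's inequality. Outside an event of probability $e^{-2t}$ we obtain, for all these $j$,
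$$\|\Gamma_j\|\le32L^2t/q+8e^{-q/2}v^2\le y_j^2 .$$
Summing over $q$ proves \eqref{eq:chernoff}.

\subsection{The potential}
Fix $\theta>0$, put $\alpha:=k-e^{-t}/2$, and take $\eps$ so small that $\sqrt\eps\le v$ and $d\sqrt\eps\le e^{-t}/4$. We define
\begin{equation}\label{eq:V}
V(b,\eta):=\inf_\Delta\frac{\Tr e^{\theta\Delta}}{\alpha-N(b-\Delta,\eta)},
\end{equation}
where $\Delta$ runs over the selfadjoint matrices with $N(b-\Delta,\eta)<\alpha$. We call such $\Delta$ admissible.

The potential controls the $k$-th eigenvalue:
\begin{equation}\label{eq:lower}
V(b,\eta)\ge\exp\bigl(\theta(\lambda_k(b)-\|S_\eta\|-v)\bigr).
\end{equation}
Indeed, let $\Delta$ be admissible, and let $l$ be the number of eigenvalues of $b-\Delta$ which exceed $\|S_\eta\|+\sqrt\eps$. Then $N(b-\Delta,\eta)\ge(1-\sqrt\eps)l$. Since $\alpha\le(1-\sqrt\eps)k$, we get $l<k$ and $\alpha-N\le k-l$. By Weyl's inequality, the $k-l$ largest eigenvalues of $\Delta$ are at least $\lambda_k(b)-\|S_\eta\|-\sqrt\eps$. This gives \eqref{eq:lower}.

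In the other direction, the choice $\Delta=(2y_0+\sqrt\eps)1$ gives
$$N(A-\Delta,\eta_0+y_0^2\id)\le\nu_{X_\fr}(0)+d\sqrt\eps\le\alpha-e^{-t}/4,$$
where $\eta_0$ is now the covariance of $X$. Hence
\begin{equation}\label{eq:upper}
V(A,\eta_0+y_0^2\id)\le4d\,e^t\exp\bigl(\theta(2y_0+v)\bigr).
\end{equation}

We next check that the infimum in \eqref{eq:V} is attained. Let $(b,\eta)$ range over a compact set; the constants in this paragraph depend on that set and on $\eps,\theta,\alpha$. A large scalar $\Delta$ shows that $V\le c_1$. Consider admissible $\Delta$ for which the quotient is at most $c_1$. Then $\lambda_1(\Delta)$ is bounded from above. It is also bounded from below, because $N<\alpha<d$. Hence $\alpha-N$ is bounded away from $0$. Suppose that the least eigenvalue of $\Delta$ is $-\ell$, with $\ell\ge0$ and unit eigenvector $u$. We have $\rho\ge c(1+\ell)^{-2}$ at $(b-\Delta,\eta)$. So by \eqref{eq:N} the logarithm of the quotient has derivative at most $c_2e^{-\theta\ell}-c_3(1+\ell)^{-2}$ in the direction $uu^*$, and this is negative for $\ell\ge\ell_*$. Thus, for each $\ell_0>\ell_*$, a minimizer over the compact set of those $\Delta$ with $\Delta\ge-\ell_0$ satisfies $\Delta\ge-\ell_*$.

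It follows that minimizers exist, that they are uniformly bounded, and that $\alpha-N$ is uniformly bounded below at them. At a minimizer the derivative vanishes, which by \eqref{eq:N} means
\begin{equation}\label{eq:opt}
\frac{\rho}{\Tr\rho}=\frac{e^{\theta\Delta}}{\Tr e^{\theta\Delta}},\qquad\Tr\rho=\theta(\alpha-N).
\end{equation}
So the Gibbs state of the numerator is the state $\av\cdot$ for which we have the estimates \eqref{eq:ward}.

\subsection{The main estimate}
Put $V_j:=V(b_j,\eta_j+y_j^2\id)$. We will show that, conditionally on the first $j$ steps and on the event $\|\Gamma_j\|\le y_j^2$,
\begin{equation}\label{eq:main}
\frac{\EE V_{j+1}}{V_j}\le1+12h\theta^2(y_j+L)^2+2h\theta L+2\theta(y_j-y_{j+1})+O(m^{-3}).
\end{equation}
The error term may depend on the laws of the $X_i$ and on $A,t,\theta,\eps$. It is uniform in $j\le J$ and in the state of the urns, because all states lie in a compact set which does not depend on $m$.

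Write $y=y_j$ and $\eta=\eta_j+y^2\id$, and let $\Delta$ be a minimizer for $V_j$. From now on $G$, $\rho$ and $\cJ$ are taken at $(b_j-\Delta,\eta)$. With $\beta$ and $\zeta$ from Section \ref{ss:urn} we put
$$T:=G\beta G,\qquad Y:=\eta(T)+\zeta(G)=P+iQ,$$
where $P$ and $Q$ are selfadjoint. Let $\xi$ be an independent symmetric random sign. We bound $V_{j+1}$ by inserting into \eqref{eq:V} the matrix
$$\Delta+W,\qquad W:=P-\xi Q,$$
which is admissible for large $m$. The first argument of $N$ then changes by $B:=\beta-W$. The second changes by $\zeta$ plus a term of order $m^{-2}$, whose mean is $-h\eta_j-(y^2-y_{j+1}^2)\id$. Note that $B$, $W$ and $\zeta$ are centered and of order $m^{-1}$.

We begin with the denominator. The definition of $Y$ gives
$$B+\zeta(G)=\beta-\eta(T)+(i+\xi)Q,\qquad\cJ(\beta-\eta(T))=T .$$
The only term of $\Phi''$ in which $\cJ$ remains is $(i+\xi)^2\Tr[Q\cJ Q]$. It has mean zero, since $\EE(i+\xi)^2=0$. Thus \eqref{eq:der} yields
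$$\EE_\xi\Phi''=-\Tr\bigl[T(\beta-\eta(T)+2iQ)\bigr].$$
We have $2iQ=Y-Y^*=\eta(T)-\eta(T^*)-2\pi i\,\zeta(\rho)$, and therefore
\begin{equation}\label{eq:cancel}
\EE_\xi\Phi''=-\Tr[G\beta G\beta]+\Tr[T\eta(T^*)]+2\pi i\Tr[\rho\,\zeta(T)].
\end{equation}
The middle term is real, so it does not contribute to $N$. The first term has mean $-h\Tr[G\eta_j(G)]$, so its contribution to $\frac12\EE\Phi''$ cancels that of the drift $-h\eta_j$ to $\Phi'$.

Consequently, the increment of $N$ is $N_1+N_2+O(m^{-3})$, with
\begin{align*}
N_1&=(w-\av W)\Tr\rho,\qquad\text{where } w:=\av{\beta+\zeta(\Re G)},\\
\EE N_2&=\bigl(\Re\EE\av{\zeta(T)}-(y^2-y_{j+1}^2)\av{\Re G}\bigr)\Tr\rho ,
\end{align*}
and $N_2=O(m^{-2})$. By \eqref{eq:zeta}, the Cauchy--Schwarz inequality and \eqref{eq:ward},
$$|\EE\av{\zeta(T)}|\le2hL\,\av{\eta_j(GG^*)}^{1/2}\av{\eta_j(G^*G)}^{1/2}\le2hL .$$
Together with \eqref{eq:norm} this gives
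\begin{equation}\label{eq:N2}
\EE N_2/\Tr\rho\le2hL+2(y-y_{j+1}).
\end{equation}

Now we estimate the size of $W$. We split $Y=\eta_j(T)+y^2T+\zeta(G)$ and treat the three parts separately. Since $\beta$ has covariance $h\eta_j$, the estimates \eqref{eq:cross}, \eqref{eq:norm} and \eqref{eq:ward} give
$$\EE\av{\eta_j(T)\eta_j(T)^*}\le hy^4\|G\|^2\av{\eta_j(GG^*)}\le hy^2 .$$
By \eqref{eq:ward} we have $y^2G^*\rho G\le\rho$, and so
$$y^4\,\EE\av{TT^*}\le y^2\,\EE\av{\beta GG^*\beta}\le hy^2 .$$
By \eqref{eq:zeta} and \eqref{eq:ward} we have $\EE\av{\zeta(G)\zeta(G)^*}\le4hL^2$. The triangle inequality now yields $\EE\av{YY^*}\le4h(y+L)^2$. The same argument, with $G^*$ in place of $G$, bounds $\EE\av{Y^*Y}$. Hence
\begin{equation}\label{eq:W}
\EE\av{W^2}=\EE\av{P^2+Q^2}=\tfrac12\EE\av{YY^*+Y^*Y}\le4h(y+L)^2 .
\end{equation}
Moreover, $\EE\av\beta^2\le hy^2$, by \eqref{eq:v} and $\|\rho\|_2\le\Tr\rho$. Since $\av{\zeta(\Re G)}=\Re\av{\zeta(G)}$, we get
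\begin{equation}\label{eq:w}
\EE w^2\le4h(y+L)^2 .
\end{equation}

It remains to combine numerator and denominator. By Duhamel's formula, the second derivative of $\Tr e^{\theta\Delta}$ in the direction $W$ is at most $\theta^2\Tr[e^{\theta\Delta}W^2]$. In view of \eqref{eq:opt}, $\log\Tr e^{\theta\Delta}$ increases by at most
$$\theta\av W+\tfrac12\theta^2\av{W^2}+O(m^{-3}),$$
and $-\log(\alpha-N)$ increases by
$$\theta(w-\av W)+\tfrac12\theta^2(w-\av W)^2+\theta N_2/\Tr\rho+O(m^{-3}).$$
We add these, exponentiate and take expectations. As $\EE w=0$ and $\av W^2\le\av{W^2}$, we find
$$\frac{\EE V_{j+1}}{V_j}\le1+\tfrac32\theta^2\bigl(\EE w^2+\EE\av{W^2}\bigr)+\theta\,\frac{\EE N_2}{\Tr\rho}+O(m^{-3}).$$
Inserting \eqref{eq:N2}, \eqref{eq:W} and \eqref{eq:w} proves \eqref{eq:main}.

\subsection{Proof of Proposition \ref{prop:one}}
In the rest of the paper $C$ and $c$ denote positive absolute constants. Let $\Omega_j$ be the event that $\|\Gamma_l\|\le y_l^2$ for all $l<j$. We apply \eqref{eq:main} successively to $V_j1_{\Omega_j}$. We have
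$$\sum_{j<J}h(y_j+L)^2\le C(v^2+L^2t\log t)=C\delta_t^2/t\quad\text{up to the value of $C$},$$
and the error terms add up to $O(Jm^{-3})=O(1/m)$. With \eqref{eq:upper} we obtain, for large $m$,
$$\EE[V_J1_{\Omega_J}]\le8d\,e^t\exp\bigl(C\theta^2\delta_t^2/t+C\theta\delta_t\bigr).$$
Choose $\theta=t/\delta_t$. By Markov's inequality and \eqref{eq:chernoff}, we have $V_J\le e^{Ct}$ outside an event of probability $2e^{-t}$.

After $J$ steps almost nothing is left to reveal:
$$\EE\|X-b_J\|_2^2=\EE\Tr\eta_J(1)=(1-h)^J\Tr\Gamma_0\le e^{-3t}d^2v^2\le e^{-t}v^2 .$$
Outside a further event of probability $2e^{-t}$ we thus have $\|X-b_J\|\le v$ and $\|S_{\eta_J+y_J^2\id}\|\le2v+2y_0$. Then \eqref{eq:lower} gives
$$\lambda_k(X)\le\theta^{-1}\log V_J+4v+2y_0\le C\delta_t .$$
This proves the Proposition.

\subsection{Proof of Theorem \ref{thm:main}}\label{ss:end}
Proposition \ref{prop:one} requires a margin $e^{-t}$ in the counting function. We remove it by means of two facts about $X_\fr$.

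First, $\nu_{X_\fr}(x)$ is an integer whenever $x$ is outside the spectrum. For $b=A-x$ and $\eps\to0$, the matrix $G$ converges to a selfadjoint matrix, which is invertible by \eqref{eq:dyson}. So $N=\frac1\pi\Im\Phi$ converges to the number of its negative eigenvalues.

Second, if $x$ belongs to the spectrum, then
\begin{equation}\label{eq:mass}
\nu_{X_\fr}(x-v)-\nu_{X_\fr}(x+v)\ge c\,d^{-3}.
\end{equation}
Let $f$ be a fixed smooth bump function, rescaled so that $0\le f\le1$, $f(x)=1$, and $f$ is supported in $(x-v,x+v)$. Its operator Lipschitz constant is at most $C/v$. Decompose $F:=f(X_\fr)=\sum_lF_l$ into Wick chaoses with respect to the $s_a$. Bo\.zejko's inequality \cite{Boz}, applied to the entries, gives $\|F_l\|\le(l+1)\|F_l\|_2$, where the last norm refers to $\Tr\otimes\tau$.

Let $S=X_\fr-A$, and let $S'$ be built in the same way from a free copy of the $s_a$. The conditional expectation of $f(A+S\cos\phi+S'\sin\phi)$ onto the algebra of the matrices and the $s_a$ is $\sum_l(\cos\phi)^lF_l$. Hence, for $0<\phi\le1$,
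$$1=\|F\|\le C\phi\,\sigma/v+\sum_l(l+1)(\cos\phi)^l\|F_l\|_2\le C\phi\sqrt d+C\phi^{-3}\|F\|_2 .$$
Taking $\phi=c/\sqrt d$ gives $\|F\|_2^2\ge c\,d^{-3}$, and \eqref{eq:mass} follows.

Now let $x_k:=\inf\{x\mid\nu_{X_\fr}(x)<k\}$. If the spectrum meets $[x_k+2v,x_k+3v]$, then \eqref{eq:mass} shows that
$$\nu_{X_\fr}(x_k+4v)\le k-c\,d^{-3}.$$
Otherwise $\nu_{X_\fr}(x_k+2v)$ is an integer smaller than $k$, and the same bound holds. We apply Proposition \ref{prop:one} at the points $x_k+4v$, with a large multiple of $t$. With probability at least $1-e^{-t}/2$ we get $\lambda_k(X)\le x_k+C\delta_t$ for all $k$ simultaneously. Since $\nu_X$ takes integer values, this means
$$\nu_X(x+C\delta_t)\le\nu_{X_\fr}(x)\qquad\text{for all }x.$$
The same statement for $-X$ gives the other inequality in the definition of $D$, and Theorem \ref{thm:main} follows.

\begin{thebibliography}{99}

\bibitem{AEK} O. Ajanki, L. Erd\H{o}s, T. Kr\"uger, Stability of the matrix Dyson equation and random matrices with correlations, Probab. Theory Related Fields 173 (2019).

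\bibitem{And} G. Anderson, Convergence of the largest singular value of a polynomial in independent Wigner matrices, Ann. Probab. 41 (2013).

\bibitem{BBvH} A. Bandeira, M. Boedihardjo, R. van Handel, Matrix concentration inequalities and free probability, Invent. Math. 234 (2023).

\bibitem{BCSvH} A. Bandeira, G. Cipolloni, D. Schr\"oder, R. van Handel, Matrix concentration inequalities and free probability II. Two-sided bounds and applications, arXiv:2406.11453.

\bibitem{BM} M. Banna, T. Mai, Berry-Esseen bounds for the multivariate $\mathcal B$-free CLT and operator-valued matrices, arXiv:2105.02044.

\bibitem{BSS} J. Batson, D. Spielman, N. Srivastava, Twice-Ramanujan sparsifiers, SIAM J. Comput. 41 (2012).

\bibitem{BMS} S. Belinschi, T. Mai, R. Speicher, Analytic subordination theory of operator-valued free additive convolution and the solution of a general random matrix problem, J. Reine Angew. Math. 732 (2017).

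\bibitem{BC} C. Bordenave, B. Collins, Norm of matrix-valued polynomials in random unitaries and permutations, arXiv:2304.05714.

\bibitem{Boz} M. Bo\.zejko, Ultracontractivity and strong Sobolev inequality for $q$-Ornstein--Uhlenbeck semigroup $(-1<q<1)$, Infin. Dimens. Anal. Quantum Probab. Relat. Top. 2 (1999).

\bibitem{BvH} T. Brailovskaya, R. van Handel, Universality and sharp matrix concentration inequalities, Geom. Funct. Anal. 34 (2024).

\bibitem{CG} G. Chistyakov, F. G\"otze, Limit theorems in free probability theory. I, Ann. Probab. 36 (2008).

\bibitem{CGP} B. Collins, A. Guionnet, F. Parraud, On the operator norm of non-commutative polynomials in deterministic matrices and iid GUE matrices, Camb. J. Math. 10 (2022).

\bibitem{EMZ} R. Eldan, D. Mikulincer, A. Zhai, The CLT in high dimensions: quantitative bounds via martingale embedding, Ann. Probab. 48 (2020).

\bibitem{EYY} L. Erd\H{o}s, H.-T. Yau, J. Yin, Rigidity of eigenvalues of generalized Wigner matrices, Adv. Math. 229 (2012).

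\bibitem{HT} U. Haagerup, S. Thorbj{\o}rnsen, A new application of random matrices: $\mathrm{Ext}(C^*_{\mathrm{red}}(F_2))$ is not a group, Ann. of Math. 162 (2005).

\bibitem{Leh} F. Lehner, Computing norms of free operators with matrix coefficients, Amer. J. Math. 121 (1999).

\bibitem{MaS} M. Maejima, N. Sakuma, The Berry--Esseen estimate in the free central limit theorem, arXiv:2608.05866.

\bibitem{MS} T. Mai, R. Speicher, Operator-valued and multivariate free Berry-Esseen theorems, arXiv:1202.2740.

\bibitem{vSW} P. von Soosten, S. Warzel, Random characteristics for Wigner matrices, Electron. Commun. Probab. 24 (2019).

\bibitem{Spe} R. Speicher, On the rate of convergence and Berry-Esseen type theorems for a multivariate free central limit theorem, arXiv:0712.2974.

\bibitem{Tro1} J. Tropp, User-friendly tail bounds for sums of random matrices, Found. Comput. Math. 12 (2012).

\bibitem{Tro2} J. Tropp, Comparison theorems for the extreme eigenvalues of a random symmetric matrix, arXiv:2603.04365.

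\bibitem{WLZ} R. Wang, L. C. Lau, H. Zhou, Derandomizing matrix concentration inequalities from free probability, arXiv:2601.08111.

\end{thebibliography}

\end{document}
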